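\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Correlated Signals, Short Conversations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Two Bayesian agents with a common prior want their estimates of a bounded quantity to differ by at most $\eps$, except with a fixed small probability. Aaronson (2005) showed that $O(\eps^{-2})$ bits of communication suffice and asked whether this is tight. We show that it is not. For every prior, $O((\eps^{-1}\log(1/\eps))^{2/3})$ bits suffice if the agents can toss private coins, and $O((\eps^{-2}\log(1/\eps))^{2/3})$ bits suffice if they cannot. Neither bound depends on how much the agents know or on how their signals are correlated.
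\end{abstract}

\section{Introduction}

Agents who share a prior cannot commonly know that their estimates take two different values \citep{aumann}. If they keep announcing their estimates, they eventually agree \citep{gp}. \citet{aaronson} asked how much they have to say. He proved that $O(1/(\delta\eps^2))$ bits bring two estimates of a $[0,1]$-valued quantity within $\eps$ of each other with probability $1-\delta$, whatever the size of the state space.

Is the quadratic dependence on $1/\eps$ necessary? Aaronson gave priors on which the standard protocol of announcing estimates needs almost $\eps^{-2}$ bits. He also found a different protocol that does better on those priors. His lower bound for arbitrary protocols is $\Omega(\log(1/\eps))$, and he left open whether the general upper bound can be improved.

This paper improves it by a polynomial factor, for every prior and every fixed $\delta$. Up to a logarithmic factor, the exponent falls from $2$ to $2/3$ with private coins (Theorem~\ref{thm:random}), and to $4/3$ for deterministic protocols (Theorem~\ref{thm:det}).

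Agreement is slow because each announcement can create a new disagreement. When Alice reveals her estimate, Bob combines it with his signal and arrives at an estimate that she cannot predict. We avoid this cycle by choosing a group of Alice's signals and a group of Bob's signals simultaneously. Alice names her group, and Bob says whether he belongs to the matching one. A topological argument provides groups and a number $z$ such that, across the signals in each group,
\[
(\text{estimate}-z)\times(\text{probability assigned to the other agent's group})
\]
is nearly proportional to a prescribed positive function. With independent signals the second factor is constant, so we could make the estimates nearly constant too. With correlated signals the second factor varies, and this is the main obstacle.

We overcome it by pooling each group with a few \emph{anchor} signals, on which the quantity is much lower than $z$. We prescribe the function above to be the effect of the anchors. Adding the right amount of them then cancels the product, and a product equal to zero gives the estimate $z$ whatever the second factor is. The agents may disagree when one of them is an anchor, but this is rare. Most of the remaining work is to show that suitable anchors exist unless a short exchange makes the problem easier.

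\paragraph*{Related Literature.} The closest work is \citet{aaronson}, whose question we answer. Later papers extend his bound in other directions. \citet{fnw} give conditions under which agreement implies accuracy. \citet{collina} replace Bayesian rationality by calibration conditions, and \citet{nayebi} studies many agents and tasks. \citet{bedaywi} use weak regularity to design short protocols that lead to good decisions. We know of no published improvement of the exponent $2$ for general priors.

Several of our tools are borrowed. Proposition~\ref{prop:repeat} uses the variance increment argument of \citet{aaronson} and \citet{fk}. The first alternative in Proposition~\ref{prop:three} is a one-sided relative of sparse weak regularity \citep{ccf}, and the trimming step in its proof is the argument behind the mixed-norm inequality of \citet{littlewood}. Lemma~\ref{lem:window} adapts the minimax selection of critical points of generating functions \citep{chaperon,viterbo}. Its proof combines a linking argument, as in the saddle point theorem \citep{rabinowitz}, with control of the derivative in a parameter, as in the monotonicity trick of \citet{struwe}. Pooling signals in proportions that put a posterior exactly at a target is familiar from Bayesian persuasion \citep{kg}. Beyond elementary analysis and probability, our proofs invoke only Brouwer's fixed point theorem and Khintchine's inequality.

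\section{Setup}\label{sec:setup}

\subsection{The Model}

Alice observes $x\in X$ and Bob observes $y\in Y$, where $X$ and $Y$ are finite. The pair is drawn from a common prior $P$. The agents estimate a function $f:X\times Y\to[0,1]$. This covers Aumann's partition model: take $x$ and $y$ to be the cells of the two partitions, and replace the quantity of interest by its expectation given both cells.

\paragraph{Timing.}
\begin{enumerate}
\item The agents fix a protocol, which may depend on $P$ and $f$.
\item The signals are drawn, and each agent observes his or her own.
\item The agents exchange bits. The transcript so far determines who speaks next and whether the conversation is over. Each bit depends on the transcript and on the speaker's signal and private coins. A protocol without coins is \emph{deterministic}.
\item Given the final transcript $\Pi$, the estimates are $A=\E[f\mid x,\Pi]$ and $B=\E[f\mid y,\Pi]$.
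\end{enumerate}
Given an agent's signal and the transcript, that agent's coins are independent of the other signal. Remembering the coins therefore does not change the estimates. The agents \emph{$(\eps,\delta)$-agree} if $\Pr(|A-B|>\eps)\le\delta$. The length of a protocol is the largest number of bits it ever uses. Shorter conversations can be padded with zeros.

A \emph{weight} on a set is a function with values in $[0,1]$ that vanishes outside the set. The probability of a transcript given $(x,y)$ has the form $u(x)v(y)$ for weights $u$ on $X$ and $v$ on $Y$. The public posterior is proportional to $P(x,y)u(x)v(y)$, and it serves as the common prior for the rest of the conversation. We always delete signals of probability zero. We write $\log$ for the binary logarithm.

\subsection{A Reduction to Short Attempts}

It is enough to find a short conversation that succeeds occasionally and can be repeated.

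\begin{definition}
An \emph{$(\eps,\delta)$-attempt} is a protocol with some final transcripts marked as successful, such that
\[
\Pr(\text{success and }|A-B|>\eps)\le\delta\Pr(\text{success}).
\]
Its \emph{yield} is $\Pr(\text{success})$.
\end{definition}

\begin{definition}
The \emph{discrepancy} of $f$ under $P$ is the maximum of $|\E[(f-\E f)uv]|$ over weights $u$ on $X$ and $v$ on $Y$.
\end{definition}

Both definitions also apply to real-valued functions other than $f$. By bilinearity, the discrepancy is attained by the indicators of two sets. In a \emph{cut step}, each agent announces whether his or her signal lies in the corresponding set. A cut step takes two bits, and the expected absolute change in the public posterior mean is at least the discrepancy. So the discrepancy cannot be large very often.

\begin{proposition}\label{prop:repeat}
Let $\Delta,q>0$. Suppose that every prior with discrepancy at most $\Delta$ has an $(\eps,\delta)$-attempt of length at most $k$ and yield at least $q$. Then every prior has a protocol for $(\eps,2\delta)$-agreement of length at most $(\Delta^{-2}+k/q)/\delta$. This protocol is deterministic if the attempts are.
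\end{proposition}

We will construct attempts of logarithmic length whose yield is of order $\eps/\Delta$.

\section{Agreement with Anchors}\label{sec:anchors}

\subsection{Balanced Groups}

A \emph{density} on $X'\subseteq X$ is a nonnegative function that vanishes outside $X'$ and has expectation one. Densities on $Y'\subseteq Y$ are defined in the same way. Gradients are taken with respect to the inner product $\langle a,a'\rangle=\E[aa']$.

\begin{definition}
Consider a compact family of pairs $(U,V)$ of weights on $X'$ and $Y'$. A \emph{selection} is a continuous map that assigns to each pair a pair of densities $(\varphi,\psi)$ with $\varphi\le CU$ and $\psi\le CV$, for some constant $C$.
\end{definition}

\begin{lemma}\label{lem:window}
Let $0<m\le\eta$, and let $X'$ and $Y'$ each have probability greater than $3\eta$. Let $G_\theta$, $\theta\in[0,1]$, be a smooth family of bilinear forms on $\R^{X'}\times\R^{Y'}$, and let $g\in\R$. Suppose that
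\begin{enumerate}[(a)]
\item the pairs with $\E[\one_{X'}-U]\le3\eta$ and $\E[\one_{Y'}-V]\le3\eta$ have a selection on which $G_0>g$;
\item the pairs with $\E U=\E V=\eta$ have a selection on which $G_1<g$.
\end{enumerate}
Then there are $\theta\in[0,1]$, densities $\varphi,\psi\le1/m$ on $X'$ and $Y'$, and numbers $d_A,d_B\ge0$ such that $G_\theta(\varphi,\psi)=g$,
\begin{equation}\label{eq:balanced}
|\nabla_\varphi G_\theta-g|\le d_A\ \text{ where }\varphi>0,\qquad
|\nabla_\psi G_\theta-g|\le d_B\ \text{ where }\psi>0,
\end{equation}
and
\begin{equation}\label{eq:slope}
\partial_\theta G_\theta(\varphi,\psi)+\frac{\eta}{m}(d_A+d_B)\le0.
\end{equation}
\end{lemma}

The hypotheses do not involve $m$. The conclusion gives groups of probability $m$, namely $m\varphi$ and $m\psi$, on which the gradients are constant up to an error proportional to $m$.

\subsection{Pooling with Anchors}

Fix $\delta\in(0,1)$ and let $L=2+\lceil4/\delta\rceil$. For a function $h:X\times Y\to\R$ and a level $z$, write
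\[
\alpha_z^v(x)=\E[(h-z)v\mid x],\qquad
\beta_z^u(y)=\E[(h-z)u\mid y],\qquad
K_z(u,v)=\E[(h-z)uv].
\]
Thus $\alpha_\ell^{v}(x)\le0$ says that a message sent by Bob with probability $v(y)$ leaves Alice with an estimate of $h$ of at most $\ell$.

\begin{proposition}\label{prop:anchors}
Let $X'\subseteq X$ and $Y'\subseteq Y$, and let $u'$ and $v'$ be weights on $X$ and $Y$. Let $\ell<z_0<z_1$, $\eta\in(0,1)$, $W\ge1$, and $\gamma,\lambda,c_A,c_B>0$. Put $\rho=(z_1-\ell)/(z_0-\ell)$ and $g=\gamma/(2W^2)$. Suppose that:
\begin{enumerate}[(i)]
\item On $X'$, $\alpha_\ell^{v'}\le0$ and $c_A\le-\alpha_{z_0}^{v'}\le Wc_A$. On $Y'$, $\beta_\ell^{u'}\le0$ and $c_B\le-\beta_{z_0}^{u'}\le Wc_B$.
\item $g(z_0-\ell)\E[u'v']\le c_Ac_B$.
\item $K_{z_0}(u,v)\ge\gamma$ for all weights $u$ on $X'$ and $v$ on $Y'$ with $\E[\one_{X'}-u]\le4\eta$ and $\E[\one_{Y'}-v]\le4\eta$.
\item $\Pr(x\in X',\ \alpha_{z_1}^v(x)>\lambda)\le\eta/2$ for every weight $v$ on $Y'$, and $2\rho^L\lambda<\eta g$.
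\end{enumerate}
Let $\Gamma\ge2$ be an upper bound for $L$, $\rho^L$, $z_1-\ell$, $1/\eta$, $g$, $1/g$, $1/c_A$ and $1/c_B$. Then for every $\eps\in(0,1]$ there is an $(\eps,\delta)$-attempt for $h$ of length $O(\log(\Gamma/\eps))$ and yield at least $\eps/(12\Gamma^{12})$.
\end{proposition}

The weights $u'$ and $v'$ are the anchors. Condition (i) says that they pull estimates down. Condition (ii) makes it unlikely that both agents are anchors at once. Conditions (iii) and (iv) supply the two selections for Lemma~\ref{lem:window}, which then finds a level between $z_0$ and $z_1$ at which the agents can agree.

\section{Arbitrary Priors}\label{sec:general}

We now look for anchors. The simplest candidates are $u'=v'=1$, which means that an agent sometimes sends a message regardless of his or her signal. The next result describes the two ways in which these candidates can fail. For $p\in(0,1]$, define
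\[
n(p)=\lceil10^9p^{-4}\rceil,\qquad
\gamma(p)=\frac{p^24^{-n(p)}}{2000},\qquad
\eta(p)=\frac{p\,\gamma(p)^3}{2000}.
\]

\begin{proposition}\label{prop:three}
Let $h$ have mean zero and discrepancy at most $1$. Let $X_0\times Y_0$ have probability at least $p$, let $J>60/p$, and put $\lambda=\eta(p)\gamma(p)J^{-L}/20$. At least one of the following holds.
\begin{enumerate}[(a)]
\item A deterministic protocol of length at most $2n(p)+2$ leads, with probability at least $p/4$, to a posterior under which $h$ has discrepancy at most $p/8$.
\item The hypotheses of Proposition~\ref{prop:anchors} can be met with $u'=v'=1$ and $\Gamma=J^L/\eta(p)$.
\item Some weight $v$ on $Y_0$ satisfies $\Pr(x\in X_0,\ \alpha_J^v(x)>\lambda)>\eta(p)/2$.
\end{enumerate}
\end{proposition}

Each alternative is useful. In (a), the fall in discrepancy more than pays for the loss of probability. In (b), we have an attempt. In (c), Bob has a message that raises Alice's estimate above $J$, and this is an anchor for $-h$. Applying the proposition once in each direction gives an anchor for each agent. We make the first anchor much more extreme than the second, and we look for the second only among signals on which the first acts. This secures condition (ii) of Proposition~\ref{prop:anchors}.

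\begin{proposition}\label{prop:attempt}
There is a constant $C=\exp(O(\delta^{-10}))$ with the following property. Let $\eps\in(0,1)$, $Z_0=\delta\eps/4$ and $Z\ge Z_0$. Every prior under which $f$ has discrepancy at most $Z$ has an $(\eps,\delta)$-attempt of length at most $C\log(2Z/Z_0)$ and yield at least $Z_0/(CZ)$.
\end{proposition}

Balancing the two costs in Proposition~\ref{prop:repeat} gives our main result.

\begin{theorem}\label{thm:random}
For every $P$, $f$ and $\eps,\delta\in(0,1)$, agents with private coins can $(\eps,\delta)$-agree after exchanging at most
\[
C_\delta\left(\frac{\log(2/\eps)}{\eps}\right)^{2/3}
\]
bits, where $C_\delta=\exp(O(\delta^{-10}))$ depends only on $\delta$.
\end{theorem}

\section{Agents without Coins}\label{sec:det}

Our attempts use coins to pool signals in the right proportions. To remove the coins, we draw them in advance, separately for every signal. This barely changes the estimates if each agent's belief is spread over many signals of the other. If instead one agent often assigns substantial probability to the other's true signal, a short hash identifies that signal.

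\begin{proposition}\label{prop:det}
Let $\eps,\delta\in(0,1)$ and $q>0$. If a prior has an $(\eps,\delta)$-attempt of length $k$ and yield at least $q$, then it has a deterministic $(2\eps,4\delta)$-attempt of length $O(k+\log(2/(\delta\eps q)))$ and yield at least $\delta\eps q/16$.
\end{proposition}

The yield loses a factor of order $\eps$, which still leaves a polynomial saving.

\begin{theorem}\label{thm:det}
For every $P$, $f$ and $\eps,\delta\in(0,1)$, some deterministic protocol makes the agents $(\eps,\delta)$-agree after at most
\[
C_\delta\left(\frac{\log(2/\eps)}{\eps^2}\right)^{2/3}
\]
bits, where $C_\delta=\exp(O(\delta^{-10}))$ depends only on $\delta$.
\end{theorem}

\section{Conclusion}

For any fixed failure probability, two Bayesians can agree within $\eps$ using polynomially fewer than $\eps^{-2}$ bits, however their signals are correlated. In particular, the standard protocol is polynomially suboptimal in the worst case over priors.

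We have not determined the optimal dependence on $\eps$, and a large gap to the logarithmic lower bound of \citet{aaronson} remains. Our dependence on $\delta$ is much worse than his, so the results give no polynomial saving for the expected distance $\E|A-B|$. Our bounds also concern communication alone. Whether the same savings can be achieved with efficient computation is a natural next question.

\appendix
\bigskip
\noindent{\LARGE\textbf{Appendices}}

\section{Proofs for Section \ref{sec:setup}}

\begin{proof}[Proof of Proposition \ref{prop:repeat}]
Proceed in stages. If the current posterior has discrepancy greater than $\Delta$, take a cut step. Otherwise run an attempt for the current posterior, and stop if it succeeds.

The public posterior mean is a martingale in $[0,1]$, so its expected squared increments sum to at most $1/4$. Each cut step has a conditional expected squared increment of at least $\Delta^2$. The expected number of cut steps is therefore at most $1/(4\Delta^2)$. The expected number of attempts is at most $1/q$. Hence the conversation ends almost surely, and it uses at most $\Delta^{-2}+k/q$ bits in expectation.

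Summing the defining inequality of an attempt over all histories shows that the final estimates differ by more than $\eps$ with probability at most $\delta$. Cut the conversation off after $(\Delta^{-2}+k/q)/\delta$ bits. By Markov's inequality, this adds at most $\delta$ to the probability of failure.
\end{proof}

\section{Proofs for Section \ref{sec:anchors}}

\begin{proof}[Proof of Lemma \ref{lem:window}]
\emph{Step 1: Smoothed quantiles.} Fix $\kappa>0$ and let $\sigma(r)=1/(1+e^{-r})$. For $a\in\R^{X'}$ and $0<t<\Pr(X')$, define
\[
Q_t(a)=\min_{\tau\in\R}\Big\{t\tau+\kappa\,\E\big[\one_{X'}\ln\big(1+e^{(a-\tau)/\kappa}\big)\big]\Big\}.
\]
The minimizer $\tau_t=\tau_t(a)$ is the unique number for which the weight $w_t=\sigma((a-\tau_t)/\kappa)$ on $X'$ has expectation $t$. It is smooth in $(t,a)$ and decreasing in $t$. The envelope theorem gives $\partial_tQ_t=\tau_t$ and $\nabla Q_t=w_t$. Since $\ln(1+e^r)-r\sigma(r)\in[0,\ln2]$, we have $0\le Q_t-\E[w_ta]\le\kappa$. Since $r\sigma(-r)\le1$, we also have, pointwise on $X'$,
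\begin{equation}\label{eq:tails}
(1-w_t)(a-\tau_t)_+\le\kappa,\qquad w_t(\tau_t-a)_+\le\kappa.
\end{equation}
For $t=\eta(2-\theta)$, let $H^A_\theta=(Q_{t+m}-Q_t)/m$. Then $\nabla H^A_\theta=(w_{t+m}-w_t)/m$ is a density bounded by $1/m$, and
\begin{equation}\label{eq:H}
\tau_{t+m}\le H^A_\theta\le\tau_t,\qquad
\partial_\theta H^A_\theta=\frac\eta m(\tau_t-\tau_{t+m})\ge0,\qquad
|H^A_\theta-\langle\nabla H^A_\theta,a\rangle|\le\frac\kappa m.
\end{equation}
Define $H^B_\theta$ on $\R^{Y'}$ in the same way.

Write $\zeta=(\varphi,\psi)$ and $\xi=(a,b)$ for points of $\R^{X'}\times\R^{Y'}$, and let $H_\theta(\xi)=H^A_\theta(a)+H^B_\theta(b)$. Obtain $\widetilde G_\theta$ by multiplying $G_\theta$ by a smooth, compactly supported function that equals one near the compact set of all pairs of densities. Set
\[
S(\theta,\zeta,\xi)=\widetilde G_\theta(\zeta)-\langle\zeta,\xi\rangle+H_\theta(\xi).
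\]
Its gradient in $(\zeta,\xi)$ is $\nabla S=(\nabla\widetilde G_\theta-\xi,\ \nabla H_\theta-\zeta)$. Both $\nabla\widetilde G_\theta$ and $\nabla H_\theta$ are bounded, and $\partial_\theta S$ is bounded below.

\emph{Step 2: Boundary values.} Let $\Sigma_0(\xi)$ be the selection in (a), applied to the weight $1-w_{2\eta+m}(a)$ on $X'$ and its counterpart on $Y'$. By \eqref{eq:tails} and \eqref{eq:H}, its first component satisfies
\[
\E[\varphi a]\le\tau_{2\eta+m}+C\kappa\le H^A_0(a)+C\kappa,
\]
and likewise for the second. Hence $S(0,\Sigma_0(\xi),\xi)\ge G_0(\Sigma_0(\xi))-2C\kappa$.

Let $\Sigma_1(\xi)$ be the selection in (b), applied to $w_\eta(a)$ and its counterpart. In the same way, $S(1,\Sigma_1(\xi),\xi)\le G_1(\Sigma_1(\xi))+2C\kappa$. Both maps are bounded and continuous. The strict inequalities in (a) and (b) are uniform by compactness. So for all small $\kappa$,
\begin{equation}\label{eq:ends}
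S(0,\Sigma_0(\xi),\xi)>g>S(1,\Sigma_1(\xi),\xi)\qquad\text{for every }\xi.
\end{equation}

\emph{Step 3: A critical point.} We claim that some point satisfies $S=g$, $\nabla S=0$ and $\partial_\theta S\le0$. Suppose not. On the closed set $\{S=g,\ \partial_\theta S\le0\}$, the norm of $\nabla S$ is positive and tends to infinity at infinity. It is therefore bounded away from zero there. Consequently, for some $T>0$,
\begin{equation}\label{eq:barrier}
\partial_\theta S+T\|\nabla S\|^2>0\qquad\text{wherever }S=g.
\end{equation}
Solve $\frac{d}{d\theta}(\zeta,\xi)=T\nabla S$ from the initial point $(\Sigma_0(\xi_0),\xi_0)$. The vector field is smooth and differs from the linear field $-T(\xi,\zeta)$ by a bounded term. The solution thus exists on $[0,1]$ and is continuous in $\xi_0$. Variation of constants gives $\zeta(1)=-\xi_0\sinh T+O(1)$, uniformly in $\xi_0$. The continuous map
\[
\xi_0\longmapsto\Sigma_1(\xi(1))-\zeta(1)=\xi_0\sinh T+O(1)
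\]
has a zero by Brouwer's theorem. By \eqref{eq:ends}, along the corresponding solution $S$ starts above $g$ and ends below $g$. When it first equals $g$, its derivative is nonpositive. This contradicts \eqref{eq:barrier} and proves the claim.

\emph{Step 4: The limit.} At the critical point, $\zeta=\nabla H_\theta(\xi)$ is a pair of densities bounded by $1/m$. The cutoff is inactive there, so $\xi=\nabla G_\theta(\zeta)$. By \eqref{eq:H}, $|G_\theta(\zeta)-g|\le2\kappa/m$. Also by \eqref{eq:H}, the inequality $\partial_\theta S\le0$ is \eqref{eq:slope}, with $d_A=\tau_t-\tau_{t+m}$ and the analogous $d_B$.

Let $\kappa\to0$. The points $\zeta$ and $\xi$ stay bounded. So do the thresholds, which lie within $O(\kappa)$ of $[\min a,\max a]$ or of $[\min b,\max b]$. Pass to a subsequence along which all these quantities and $\theta$ converge. In the limit, $G_\theta(\varphi,\psi)=g$ and \eqref{eq:slope} holds. Moreover, $\varphi$ vanishes wherever $a\notin[\tau_{t+m},\tau_t]$, because there $w_t$ and $w_{t+m}$ have the same limit. By bilinearity $\E[\varphi a]=g$, so $g$ lies in this interval too. This proves the first half of \eqref{eq:balanced}, and the second half is symmetric.
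\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:anchors}]
Let $n=\lceil2\Gamma^3/\eps\rceil$ and $m=\eta/n$. For $z\in[z_0,z_1]$, define $\omega_z=-\alpha_z^{v'}/c_A$ on $X'$ and $\omega'_z=-\beta_z^{u'}/c_B$ on $Y'$. Since $c_A\omega_z=-\alpha_\ell^{v'}+(z-\ell)\E[v'\mid x]$, condition (i) gives
\begin{equation}\label{eq:omega}
\omega_z\ge1,\qquad
(z-\ell)\E[v'\mid x]\le c_A\omega_z,\qquad
0\le(z-\ell)\,\partial_z\ln\omega_z\le1.
\end{equation}
The analogous bounds hold for $\omega'_z$. Put $z=\ell+(z_0-\ell)\rho^\theta$ and
\[
G_\theta(\varphi,\psi)=\rho^{L\theta}K_z(\varphi/\omega_z,\ \psi/\omega'_z).
\]

\emph{Step 1: Applying Lemma \ref{lem:window}.} Fix any $D\subseteq X'$ with $\Pr(D)\le\eta$. We apply the lemma to $X'\setminus D$ and $Y'$. Condition (iii) forces $\Pr(X'),\Pr(Y')>4\eta$, so these sets are large enough.

For hypothesis (a), select $\varphi=\omega_{z_0}U/\E[\omega_{z_0}U]$ and $\psi=\omega'_{z_0}V/\E[\omega'_{z_0}V]$. The denominators are bounded away from zero and are at most $W$. By (iii), $G_0\ge\gamma/W^2>g$.

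For hypothesis (b), select $\psi=V/\eta$ and consider the weight $\bar v=V/\omega'_{z_1}$. Let $\chi(x)$ equal $1$ when $\alpha^{\bar v}_{z_1}(x)\le\lambda$, equal $0$ when $\alpha^{\bar v}_{z_1}(x)\ge2\lambda$, and interpolate linearly in between. By (iv), $\E[U\chi]\ge\eta/2$. Select $\varphi=U\chi/\E[U\chi]$. Then $G_1\le2\rho^L\lambda/\eta<g$.

Take $\theta,\varphi,\psi,d_A,d_B$ from the lemma, and define
\[
u=\varphi/\omega_z,\quad v=\psi/\omega'_z,\quad\mu=\E[uv],\quad
(s,e_A,e_B)=\rho^{-L\theta}(g,d_A,d_B).
\]
Since $\nabla_\varphi G_\theta=\rho^{L\theta}\alpha_z^v/\omega_z$, and similarly for $\psi$, \eqref{eq:balanced} reads
\begin{equation}\label{eq:source}
|\alpha_z^v-s\omega_z|\le e_A\omega_z\ \text{ where }u>0,\qquad
|\beta_z^u-s\omega'_z|\le e_B\omega'_z\ \text{ where }v>0.
\end{equation}
Differentiate $G_\theta$ using $dz/d\theta=(z-\ell)\ln\rho$. By \eqref{eq:balanced} and the last bound in \eqref{eq:omega},
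\[
\frac{\partial_\theta G_\theta}{\ln\rho}\ge Lg-(z-\ell)\rho^{L\theta}\mu-(g+d_A)-(g+d_B).
\]
We have $\eta/m=n\ge2\ln\rho$, so \eqref{eq:slope} gives
\[
(L-2)s+\frac{n}{2\ln\rho}(e_A+e_B)\le(z-\ell)\mu.
\]
The choice of $n$ and the bound $s\ge g\rho^{-L}$ now imply
\begin{equation}\label{eq:three}
\frac{s}{z-\ell}\le\frac{\mu}{L-2},\qquad
e_A+e_B\le\frac{\eps\mu}{L},\qquad
\mu\ge\Gamma^{-3}.
\end{equation}

\emph{Step 2: Adding the anchors.} Let $\tilde u=u+su'/c_B$ and $\tilde v=v+sv'/c_A$. Let $A$ and $B$ be the estimates of $h$ under the posterior proportional to $P\tilde u\tilde v$. Where $u>0$, \eqref{eq:source} gives
\[
|A-z|\;\E[\tilde v\mid x]=|\alpha_z^v-s\omega_z|\le e_A\omega_z.
\]
Since $v\le\tilde v$ and $\E[u\omega_z]=1$, it follows that $\E[uv|A-z|]\le e_A$. In the same way $\E[uv|B-z|]\le e_B$. By \eqref{eq:three} and Markov's inequality,
\[
\E\big[uv\,\one_{\{|A-B|>\eps\}}\big]\le\mu/L.
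\]
The product $\tilde u\tilde v$ has three terms besides $uv$. By \eqref{eq:omega}, both $(s/c_A)\E[uv']$ and $(s/c_B)\E[u'v]$ are at most $s/(z-\ell)$. Also $s(z-\ell)\le g(z_0-\ell)$, so (ii) gives $s^2\E[u'v']/(c_Ac_B)\le s/(z-\ell)$. By \eqref{eq:three}, each of these terms has expectation at most $\mu/(L-2)$. Since $\E[\tilde u\tilde v]\ge\mu$, the posterior probability that $|A-B|>\eps$ is at most $4/(L-2)\le\delta$.

\emph{Step 3: The protocol.} Carry out Steps 1 and 2 for $j=1,\dots,n$, with
\[
D=\Big\{x:\sum_{i<j}m\varphi_i(x)\ge1\Big\}
\]
in round $j$. Markov's inequality gives $\Pr(D)\le nm=\eta$, as required. Each $m\varphi_j$ is at most $1$ and vanishes on the set $D$ of its round, so $\sum_jm\varphi_j\le2$. Since $u_j\le\varphi_j$ and $s_j\le g$,
\[
\sum_jm\tilde u_j\le2+g/c_B\le2\Gamma^2,\qquad
m\tilde v_j\le1+g/c_A\le2\Gamma^2.
\]
Alice sends $j$ with probability $m\tilde u_j(x)/(2\Gamma^2)$, and sends $0$ with the remaining probability. On receiving $j\ge1$, Bob declares success with probability $m\tilde v_j(y)/(2\Gamma^2)$. By Step 2, this is an $(\eps,\delta)$-attempt. Its length is $\lceil\log(n+1)\rceil+1$. Since $n\le3\Gamma^3/\eps$, its yield is at least
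\[
\frac{nm^2\Gamma^{-3}}{4\Gamma^4}=\frac{\eta^2}{4n\Gamma^7}\ge\frac{\eps}{12\Gamma^{12}}.\qedhere
\]
\end{proof}

\section{Proofs for Section \ref{sec:general}}

We use the following observation repeatedly. If $h$ has mean zero and discrepancy at most $1$, then for every weight $v$ the positive and negative parts of $\alpha_0^v$ each have expectation at most $1$. The same holds for $\beta_0^u$.

\begin{proof}[Proof of Proposition \ref{prop:three}]
Write $n,\gamma,\eta$ for $n(p),\gamma(p),\eta(p)$. Let $\ell=20/p$ and $z_0=3\ell$.

\emph{Step 1: Trimming.} Take a maximal family of disjoint sets $E_1,\dots,E_k\subseteq X$, each of probability at most $p\gamma^2/500$, such that the functions $b_j(y)=\E[h\one_{E_j}\mid y]$ satisfy $\E|b_j|>\gamma$. For any signs $\sigma_j$, splitting into positive and negative parts and using the discrepancy bound gives $\E|\sum_j\sigma_jb_j|\le4$. For independent uniform signs, Khintchine's inequality states that
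\[
\E_\sigma\Big|\sum_j\sigma_jb_j\Big|\ge\Big(\frac13\sum_jb_j^2\Big)^{1/2},
\]
and the right side is at least $\sum_j|b_j|/\sqrt{3k}$. Hence $k\le48/\gamma^2$, and $\bigcup_jE_j$ has probability at most $p/10$.

Let $u$ be a weight that vanishes on $\bigcup_jE_j$ and has $\E u\le4\eta$. For $t\ge\gamma$, the set $\{u>t\}$ has probability at most $p\gamma^2/500$. By maximality, $|K_0(\one_{\{u>t\}},v)|\le\gamma$ for every weight $v$. For $t<\gamma$, the same quantity is at most $1$. Integrating over $t\in[0,1]$ gives
\begin{equation}\label{eq:small}
|K_0(u,v)|\le2\gamma\qquad\text{for every weight }v.
\end{equation}

Remove from $X_0$ the set $\bigcup_jE_j$ and all $x$ with $|\E[h\mid x]|>\ell$. The latter have probability at most $2/\ell=p/10$. Treat $Y_0$ symmetrically. The remaining rectangle $R$ has probability at least $p/2$.

\emph{Step 2: Some rectangle $X'\times Y'\subseteq R$ has $K_{z_0}(\one_{X'},\one_{Y'})\ge5\gamma$.} Assume this, and assume that (c) fails. We check the hypotheses of Proposition~\ref{prop:anchors} with $u'=v'=1$, $z_1=J$, $W=2$ and $c_A=c_B=2\ell$. Here $g=\gamma/8$ and $1<\rho\le J$.

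Condition (i) holds because the agents' estimates lie in $[-\ell,\ell]$ on $R$. Condition (ii) reads $2\ell g\le4\ell^2$. For (iii), \eqref{eq:small} and its counterpart for $Y$ give
\[
K_0(\one_{X'},\one_{Y'})-K_0(u,v)=K_0(\one_{X'}-u,\one_{Y'})+K_0(u,\one_{Y'}-v)\le4\gamma.
\]
Since $z_0>0$, it follows that $K_{z_0}(u,v)\ge K_{z_0}(\one_{X'},\one_{Y'})-4\gamma\ge\gamma$. Condition (iv) holds because (c) fails and $2\rho^L\lambda\le\eta\gamma/10<\eta g$. All the quantities that $\Gamma$ must bound are at most $J^L/\eta$. This proves (b).

\emph{Step 3: No such rectangle exists.} We prove (a). The agents use two bits to determine whether $(x,y)\in R$. If so, they take $n$ cut steps for $h$. For the rest of the proof, probabilities are conditional on $R$, and $\E_t$ also conditions on the first $t$ cut steps. Let
\[
M_t=\E_th,\qquad N_t=\E_t(z_0-M_n)_+,\qquad D_t=\E_t(M_n-z_0)_+,
\]
so that $M_t=z_0-N_t+D_t$. There are at most $4^n$ final transcripts, each corresponding to a rectangle in $R$. Hence
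\[
D_0\le4^n\cdot5\gamma\cdot\frac2p=\frac p{200}.
\]
Also $|M_0|\le2/p$, so $N_0\le63/p$.

Let $d_t=\sqrt{N_t}-\E_t\sqrt{N_{t+1}}$, which is nonnegative by Jensen's inequality. The sum $\sum_{t<n}\E d_t$ telescopes to at most $\sqrt{63/p}$. Fix $t<n$ with $\E d_t\le\sqrt{63/p}/n$. By the Cauchy--Schwarz inequality,
\[
\big(\E_t|N_{t+1}-N_t|\big)^2
\le\E_t\big(\sqrt{N_{t+1}}-\sqrt{N_t}\big)^2\;\E_t\big(\sqrt{N_{t+1}}+\sqrt{N_t}\big)^2
\le2\sqrt{N_t}\,d_t\cdot4N_t.
\]
The discrepancy after $t$ cut steps is therefore at most
\[
\E_t|M_{t+1}-M_t|\le\big(8N_t^{3/2}d_t\big)^{1/2}+2D_t.
\]
With probability at least $1/2$, each of $N_t$, $d_t$ and $D_t$ is at most six times its expectation. In that event the discrepancy is at most
\[
\frac{1700}{p\sqrt n}+\frac{12p}{200}\le\frac p8.
\]
Since $R$ has prior probability at least $p/2$, stopping after $t$ cut steps proves (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:attempt}]
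Define constants, depending only on $\delta$, in the following order:
\[
r=(3L+7)L+2,\quad p_1=1,\quad p_2=\frac{\eta(p_1)}{8r},\quad
p_3=\frac{p_2\,\eta(p_2)}{4r},\quad\Lambda=\frac{10^6L}{p_3^3},
\]
\[
J_1=\Lambda^{3L+7},\qquad J_2=\Lambda^3,\qquad t=J_2/L,\qquad\Gamma=\Lambda^r.
\]
For $i=1,2$, the number $\Lambda$ exceeds $60/p_i$, $4/\eta(p_i)$ and $20/(\eta(p_i)\gamma(p_i))$. We have $1/p_2=O(L^2)$, $\log\Lambda=O(L^8)$ and $\log\Gamma=O(L^{10})$. Let $C$ be a sufficiently large absolute multiple of $\Gamma^{12}$.

We use induction on $\lceil\log(Z/Z_0)\rceil$. If $Z=Z_0$, then before any communication $\E|A-B|\le4Z_0=\delta\eps$. The empty protocol is then an attempt with yield one.

Let $Z>Z_0$ and $h=(f-\E f)/Z$. We will apply Proposition~\ref{prop:three} twice, with $(p,J)=(p_1,J_1)$ and with $(p,J)=(p_2,J_2)$. Alternatives (a) and (b) finish the proof in either application:
\begin{itemize}
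\item In alternative (a), run the given protocol. If the discrepancy of $f$ is then at most $pZ/8$, continue with the attempt for $Z'=\max\{Z_0,pZ/8\}$ given by induction. Otherwise declare failure. If $Z'=Z_0$, the yield is at least $p/4$ and the length is at most $2n(p)+2$. If $Z'>Z_0$, the yield is at least $(p/4)\cdot8Z_0/(CpZ)$ and the length is at most $2n(p)+2+C(\log(2Z/Z_0)-3)$. Both cases meet the required bounds.
\item In alternative (b), $J^L/\eta(p)\le\Gamma$. Apply Proposition~\ref{prop:anchors} with tolerance $Z_0/Z$. The result is an $(\eps,\delta)$-attempt for $f$ that meets the required bounds.
\end{itemize}
So assume that (c) occurs both times. It suffices to verify the hypotheses of Proposition~\ref{prop:anchors} for $-h$, with the bound $\Gamma$.

\emph{Step 1: The first anchor.} Apply Proposition~\ref{prop:three} to $X\times Y$ with $(p_1,J_1)$ and with the roles of the agents exchanged. We obtain a weight $u'$ such that $\beta^{u'}_{J_1}>\Lambda^{1-r}$ on a set of probability greater than $\eta(p_1)/2$. We have $\beta^{u'}_{J_1}\le\beta^{u'}_t\le\beta^{u'}_0$, and $\Pr(\beta_0^{u'}>\Lambda)\le1/\Lambda\le\eta(p_1)/4$. Divide $[\Lambda^{1-r},\Lambda]$ into $r$ intervals whose endpoints have ratio $\Lambda$. By the pigeonhole principle, there are a set $Y'$ with $\Pr(Y')\ge2p_2$ and a number $c_B\ge\Lambda^{1-r}$ such that
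\begin{equation}\label{eq:first}
\beta^{u'}_{J_1}>0\quad\text{and}\quad c_B\le\beta_t^{u'}\le\Lambda c_B\qquad\text{on }Y'.
\end{equation}

\emph{Step 2: The second anchor.} Let $X_0=\{x:\Pr(Y'\mid x)\ge p_2\}$, so that $\Pr(X_0\times Y')\ge p_2$. Apply Proposition~\ref{prop:three} to $X_0\times Y'$ with $(p_2,J_2)$. We obtain a weight $v'$ \emph{on $Y'$} such that $\alpha^{v'}_{J_2}>\Lambda^{-3L-1}$ on a subset of $X_0$ of probability greater than $\eta(p_2)/2$. As in Step 1, there are a set $X'\subseteq X_0$ with $\Pr(X')\ge\eta(p_2)/(4r)$ and a number $c_A\ge\Lambda^{-3L-1}$ such that
\begin{equation}\label{eq:second}
\alpha^{v'}_{J_2}>0\quad\text{and}\quad c_A\le\alpha_t^{v'}\le\Lambda c_A\qquad\text{on }X'.
\end{equation}
By the definition of $X_0$, $\Pr(X'\times Y')\ge p_3$.

\emph{Step 3: Verification.} In Proposition~\ref{prop:anchors}, take the function $-h$ and
\[
\ell=-J_2,\quad z_0=-t,\quad z_1=0,\quad W=\Lambda,\quad
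\eta=\frac{p_3}{16},\quad\gamma=\frac{tp_3}4,\quad\lambda=\frac2\eta.
\]
Then $\rho=L/(L-1)$, $\rho^L\le4$, and $g=\Lambda p_3/(8L)\in[1,\Lambda]$. We continue to write $\alpha$ and $\beta$ for the quantities defined by $h$. Those defined by $-h$ at level $z$ are $-\alpha_{-z}$ and $-\beta_{-z}$.

Condition (i) follows from \eqref{eq:first}, \eqref{eq:second} and $J_1\ge J_2$.

For (ii), \eqref{eq:first} gives $(J_1-t)\E[u'\mid y]\le\beta_t^{u'}(y)\le\Lambda c_B$ on $Y'$. Since $v'$ vanishes outside $Y'$, we get $\E[u'v']\le2\Lambda c_B/J_1$. Therefore
\[
g(z_0-\ell)\E[u'v']\le\Lambda\cdot\Lambda^3\cdot\frac{2\Lambda c_B}{\Lambda^{3L+7}}\le\Lambda^{-3L-1}c_B\le c_Ac_B.
\]

For (iii), the weights in question have $\E[uv]\ge p_3-8\eta=p_3/2$. Hence $\E[(t-h)uv]\ge tp_3/2-1\ge\gamma$.

For (iv), Markov's inequality gives $\Pr(-\alpha_0^v>\lambda)\le1/\lambda=\eta/2$. Moreover $2\rho^L\lambda\le16/\eta<\eta g$, because $\Lambda>2^{15}L/p_3^3$.

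Finally, every quantity that $\Gamma$ must bound is at most $\Lambda^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Apply Proposition~\ref{prop:attempt} with $\delta/2$ in place of $\delta$ and with $Z=\Delta=(\eps/\log(2/\eps))^{1/3}$, which lies in $[Z_0,1]$. Up to factors $\exp(O(\delta^{-10}))$, the attempts have length at most $\log(2/\eps)$ and yield at least $\eps/\Delta$. Proposition~\ref{prop:repeat} gives the result, since
\[
\Delta^{-2}=\frac{\Delta\log(2/\eps)}{\eps}=\left(\frac{\log(2/\eps)}\eps\right)^{2/3}.\qedhere
\]
\end{proof}

\section{Proofs for Section \ref{sec:det}}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Let $q_0=\delta\eps q/16$ and $\vartheta=(\delta\eps q/2^{k+2})^2$. Call $(x,y)$ \emph{heavy} if $P(x\mid y)\ge\vartheta$ or $P(y\mid x)\ge\vartheta$. Let $p_H$ be the probability of a heavy pair.

\emph{Case 1: $p_H>2q_0$.} By symmetry, assume that $P(x\mid y)\ge\vartheta$ with probability at least $q_0$. Call the signals $x'$ with $P(x'\mid y)\ge\vartheta$ Bob's \emph{candidates}. There are at most $1/\vartheta$ of them.

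Alice sends a hash of $x$ with $\lceil2/(\vartheta\delta\eps q_0)\rceil$ possible values. If some candidate has this hash, Bob takes the first such $x'$, declares success, and sends a multiple $c$ of $\eps$ nearest to $f(x',y)$. The yield is at least $q_0$. For a uniformly random hash function, Bob picks some $x'\ne x$ with probability at most $\delta\eps q_0/2$. Fix a hash function that meets this bound.

On success, $(|f-c|-\eps/2)_+$ is at most the indicator of $x'\ne x$. By Jensen's inequality, $(|A-c|-\eps/2)_+$ and $(|B-c|-\eps/2)_+$ each integrate to at most $\delta\eps q_0/2$ over the successful transcripts. If $|A-B|>2\eps$, their sum exceeds $\eps$. So success and $|A-B|>2\eps$ occur together with probability at most $\delta q_0$. The length is $O(k+\log(2/(\delta\eps q)))$.

\emph{Case 2: $p_H\le2q_0$.} For every signal of each agent, draw an independent copy of that agent's coins. Any realization of this table defines a deterministic protocol, with the same transcripts marked as successful. Averaged over the table, the signals and the transcript have the same joint law as in the original attempt.

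A transcript $\pi$ occurs exactly when $\hat u_\pi(x)\hat v_\pi(y)=1$, where each indicator depends only on the coins of its own signal. Let $u_\pi(x)$ and $v_\pi(y)$ be the means of these indicators, so that $\sum_\pi u_\pi v_\pi=1$. Let $A_\pi(x)$ be Alice's estimate in the original attempt, and let $\hat A_\pi(x)$ be her estimate under the deterministic protocol. Estimates after events of probability zero are set to $0$. Since $\sum_yP(y\mid x)(f-A_\pi(x))v_\pi(y)=0$,
\[
|\hat A_\pi(x)-A_\pi(x)|\;\E[\hat v_\pi\mid x]
=\Big|\sum_yP(y\mid x)\big(f(x,y)-A_\pi(x)\big)\big(\hat v_\pi(y)-v_\pi(y)\big)\Big|.
\]
The summands are centered, mutually independent, and independent of $\hat u_\pi(x)$. Those from pairs that are not heavy have total variance at most $\vartheta$. A summand from a heavy pair has expected absolute value at most $2P(y\mid x)v_\pi(y)$.

Multiply by $P(x)\hat u_\pi(x)$, and sum over $x$ and the at most $2^k$ transcripts. Do the same for Bob. Averaging over the table gives
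\[
\E\big[|\hat A-A|+|\hat B-B|\big]\le2\big(2^k\sqrt\vartheta+2p_H\big)\le\delta\eps q.
\]
Let $q'\ge q$ be the original yield. On average over the table, the yield is $q'$, and success and $|\hat A-\hat B|>2\eps$ occur together with probability at most $\delta q'+\delta q\le2\delta q'$. Some table therefore satisfies
\[
\Pr(\text{success})-\frac1{4\delta}\Pr(\text{success and }|\hat A-\hat B|>2\eps)\ge\frac{q'}2.
\]
This table defines a deterministic $(2\eps,4\delta)$-attempt of length at most $k$ and yield at least $q/2\ge q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Apply Propositions~\ref{prop:attempt} and \ref{prop:det} with $(\eps/2,\delta/8)$ in place of $(\eps,\delta)$ and with $Z=\Delta=(\eps^2/\log(2/\eps))^{1/3}$, which lies in $[Z_0,1]$. We obtain deterministic $(\eps,\delta/2)$-attempts. Up to factors $\exp(O(\delta^{-10}))$, they have length at most $\log(2/\eps)$ and yield at least $\eps^2/\Delta$. Proposition~\ref{prop:repeat} gives the result, since
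\[
\Delta^{-2}=\frac{\Delta\log(2/\eps)}{\eps^2}=\left(\frac{\log(2/\eps)}{\eps^2}\right)^{2/3}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem[Aaronson(2005)]{aaronson}
Aaronson, S. (2005). The complexity of agreement. \emph{Proceedings of the 37th ACM Symposium on Theory of Computing}, 634--643. arXiv:cs/0406061.

\bibitem[Aumann(1976)]{aumann}
Aumann, R. J. (1976). Agreeing to disagree. \emph{Annals of Statistics} 4, 1236--1239.

\bibitem[Bedaywi et al.(2026)]{bedaywi}
Bedaywi, M., S. Emmons, N. Haghtalab, and S. Russell (2026). Computationally efficient collaborative communication via regularity-based coarsening. arXiv:2608.05327.

\bibitem[Chaperon(1991)]{chaperon}
Chaperon, M. (1991). Lois de conservation et g\'eom\'etrie symplectique. \emph{Comptes Rendus de l'Acad\'emie des Sciences, S\'erie I} 312, 345--348.

\bibitem[Coja-Oghlan et al.(2010)]{ccf}
Coja-Oghlan, A., C. Cooper, and A. Frieze (2010). An efficient sparse regularity concept. \emph{SIAM Journal on Discrete Mathematics} 23, 2000--2034.

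\bibitem[Collina et al.(2024)]{collina}
Collina, N., S. Goel, V. Gupta, and A. Roth (2024). Tractable agreement protocols. arXiv:2411.19791.

\bibitem[Frieze and Kannan(1999)]{fk}
Frieze, A., and R. Kannan (1999). Quick approximation to matrices and applications. \emph{Combinatorica} 19, 175--220.

\bibitem[Frongillo et al.(2021)]{fnw}
Frongillo, R., E. Neyman, and B. Waggoner (2021). Agreement implies accuracy for substitutable signals. arXiv:2111.03278.

\bibitem[Geanakoplos and Polemarchakis(1982)]{gp}
Geanakoplos, J. D., and H. M. Polemarchakis (1982). We can't disagree forever. \emph{Journal of Economic Theory} 28, 192--200.

\bibitem[Kamenica and Gentzkow(2011)]{kg}
Kamenica, E., and M. Gentzkow (2011). Bayesian persuasion. \emph{American Economic Review} 101, 2590--2615.

\bibitem[Littlewood(1930)]{littlewood}
Littlewood, J. E. (1930). On bounded bilinear forms in an infinite number of variables. \emph{Quarterly Journal of Mathematics} 1, 164--174.

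\bibitem[Nayebi(2025)]{nayebi}
Nayebi, A. (2025). Intrinsic barriers and practical pathways for human-AI alignment: An agreement-based complexity analysis. arXiv:2502.05934.

\bibitem[Rabinowitz(1986)]{rabinowitz}
Rabinowitz, P. H. (1986). \emph{Minimax Methods in Critical Point Theory with Applications to Differential Equations}. American Mathematical Society.

\bibitem[Struwe(1988)]{struwe}
Struwe, M. (1988). The existence of surfaces of constant mean curvature with free boundaries. \emph{Acta Mathematica} 160, 19--64.

\bibitem[Viterbo(1992)]{viterbo}
Viterbo, C. (1992). Symplectic topology as the geometry of generating functions. \emph{Mathematische Annalen} 292, 685--710.
\end{thebibliography}

\end{document}
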